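# Uniform Merging and Stability of Dispersive Shock Waves — Korteweg–de Vries Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Step-like solutions of the Korteweg–de Vries equation are shown to stay, for all time, within a bounded $L^2(\mathbb R)$ distance of one single-phase dispersive shock wave (DSW) with a slowly varying phase shift. The squared distance and the shift are at most an absolute constant times the width of the initial transition. The data may be large and discontinuous, both edges of the DSW are included, and the constant does not depend on the dispersion. Consequently, any number of steps spread over a length $\ell$ merge in time $\mathcal O(\ell)$, uniformly in the zero-dispersion limit. The distance bound and the merging time are both of optimal order.

## 1. Introduction

In a weakly dispersive medium, a compressive step turns into an expanding wave train called a dispersive shock wave (DSW). Several steps produce several trains, which overlap. Ablowitz and Baldwin [1] argued, by matched asymptotics, that for the Korteweg–de Vries (KdV) equation only one single-phase DSW survives. Their result, like the rigorous results that followed, fixes the data and the dispersion and then lets $t\to\infty$. Here we prove one inequality that holds at every time and for every value of the dispersion. It shows that the DSWs merge, and it determines how long this takes.

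We consider
$$u_t+uu_x+\varepsilon^2u_{xxx}=0,\qquad u(x,0)=u_*(x)-6c^2v(x),\tag{1}$$
where $\varepsilon,c>0$, $u_*=0$ for $x<0$, $u_*=-6c^2$ for $x>0$, and $v\in L^1\cap L^2$ is real. Let $N_b$ be the number of negative eigenvalues of $-\varepsilon^2\partial_x^2-c^2|v|$. The *width* of the data is
$$L=\int(|v|+v^2)\,dx+\frac\varepsilon c(1+N_b).\tag{2}$$
It is finite whenever $\int|xv|\,dx<\infty$, because [12, §III]
$$N_b\le1+\min\left\{\frac{c^2}{\varepsilon^2}\int|xv|\,dx,\ \ \frac{\sqrt2\,c}{\varepsilon}\Big(\int x^2|v|\,dx\int|v|\,dx\Big)^{1/4}\right\}.\tag{3}$$

Let $K$ and $E$ be the complete elliptic integrals with parameter $m\in(0,1)$. The function
$$\xi(m)=2(1+m)-\frac{4m(1-m)K}{E-(1-m)K}\tag{4}$$
increases from $-6$ to $4$. So $x/t=c^2(\xi(m)-6)$ defines $m(x/t)$ in the *fan* $-12c^2t<x<-2c^2t$. The Gurevich–Pitaevskii DSW [2] with phase shift $\Delta(x)$ is
$$U_\Delta=6c^2m\left\{2\,\mathrm{cn}^2\Big(\frac c\varepsilon\big[x+2c^2(2-m)t+2K\Delta\big]\,\Big|\,m\Big)-1\right\}\tag{5}$$
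in the fan. We set $U_\Delta=0$ to the left of the fan and $U_\Delta=-6c^2$ to its right.

**Theorem.** *There is an absolute constant $C$ with the following property. For all $\varepsilon,c>0$, all data with $L<\infty$, and every $t>0$, there is a phase shift $\Delta$, locally in $H^1$ on the fan, such that*
$$\int_{\mathbb R}\Big(\frac{u-U_\Delta}{6c^2}\Big)^2dx+\int_{\rm fan}(1-m)^2\Delta_x^2\,dx+\int_0^1|\Delta|\,dm\le CL.\tag{6}$$

The fan has length $10c^2t$, while the right side of (6) does not grow. The second term says that the local wavenumber is close to the one given by Whitham theory. The third bounds the displacement of the wave train. Four consequences are immediate.

1. **Merging time.** Suppose that $-6c^2\le u(x,0)\le0$ and that $v=0$ for $|x|>\ell$. Then $L\le6\ell+2\varepsilon/c$, however many steps there are. The mean-square error over the fan is at most $C(\ell+\varepsilon/c)/(c^2t)$.
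2. **Size of the interaction region.** At every time, the set where $|u-U_\Delta|>6c^2\eta$ has length at most $CL/\eta^2$.
3. **Order of limits.** If $\int x^2|v|\,dx<\infty$, then $L$ stays bounded as $\varepsilon\to0$. The mean-square error is therefore $\mathcal O(1/t)$ uniformly for $0<\varepsilon\le1$. In this sense the long-time and zero-dispersion limits commute.
4. **A single step.** If $v=0$, then $\|u-U_\Delta\|_{L^2}^2\le Cc^3\varepsilon$ for all $t$.

Khruslov [3] found the soliton train at the front of the DSW. Merging was studied by Grava and Tian [4] at zero dispersion, and by Ablowitz, Baldwin and Hoefer [5] at fixed dispersion. Egorova, Gladka, Kotlyarov and Teschl [6] treated the long-time problem by Riemann–Hilbert methods. The strongest result we know inside the fan is that of Egorova, Piorkowski and Teschl [7]. They obtain an explicit phase and a pointwise error $\mathcal O(1/t)$ for fixed, smooth, exponentially decaying data, in sectors that avoid both edges. The region ahead of the fan is treated in [8], and the front of the modified KdV shock in [9]. Stability up to a phase modulation was proved for periodic KdV waves by Rodrigues [10] at the linear level, and by Bukieda and de Rijk [11] at the nonlinear level. We know of no earlier estimate for the KdV DSW that is uniform in the data, the time and the dispersion.

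In §2 we collect what we need from the inverse scattering transform (IST) and bound the scattering data in terms of $L$. We then estimate the solution ahead of the DSW (§3.1), compare its mass and wave count with their Whitham values (§3.2), and close the estimate on the whole line (§3.3). Optimality and comparisons are in §4.

## 2. IST solution

Put $u=-6c^2(1+q)$, and take $c(x+6c^2t)/\varepsilon$ and $c^3t/\varepsilon$ as the new $x$ and $t$. Then
$$q_t=6qq_x-q_{xxx},\qquad q(x,0)=-\mathbf 1_{x<0}+v.\tag{7}$$
Each term in (6) scales as a length. So from now on $L=\int(|v|+v^2)dx+1+N_b\ge1$, the fan is $-6t<x<4t$, and $x=\xi(m)t$ there. With $V=2(1+m)$, the wave (5) becomes
$$Q=2m\,\mathrm{sn}^2(x-Vt+2K\Delta\,|\,m)-1-m\tag{8}$$
in the fan, with $Q=-1$ on its left and $Q=0$ on its right. We write $\mathcal E=\int_{\mathbb R}(q-Q)^2dx$. The letter $C$ denotes absolute constants.

Until the last step of §3.3, we assume that $q(\cdot,0)$ is smooth and that $v$ has compact support. The solution is then smooth and tends rapidly to its limits, together with its derivatives [14].

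**Scattering data.** The following facts are standard [6, 7, 15]. Let $H=-\partial_x^2+q$, and write the spectral parameter as $\lambda=k^2=-\kappa^2$, with $k=i\kappa$ and $k_1=\sqrt{k^2+1}$. Let $\psi=Fe^{ikx+4ik^3t}$ solve $H\psi=\lambda\psi$, with $F\to1$ as $x\to+\infty$. Set
$$\Lambda=e^{2ikx+8ik^3t}=e^{8\kappa^3t-2\kappa x},\qquad I(x)=\int_x^\infty q(y,t)\,dy.$$
Then $\psi^2=\Lambda F^2$, and $F=1+I/(2\kappa)+\mathcal O(\kappa^{-2})$ for large $|\kappa|$.

At $t=0$, let $\varphi\sim e^{-ik_1x}$ be the left Jost solution, and let $\mathcal W=\varphi_x\psi-\varphi\psi_x$. The scattering data are the right reflection coefficient $R(k)$, with $|R|\le1$, and a finite positive measure $\rho$ in $\kappa$. On $(0,1)$ this measure has density $\rho'=2\kappa k_1/(\pi|\mathcal W|^2)$. It also has atoms at the points $\kappa_j>1$ for which $-\kappa_j^2$ is an eigenvalue.

For every $(x,t)$, the diagonal Green's function of $H$ is $G(z)=\int(\lambda-z)^{-1}d\mu(\lambda)$, where
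$$d\mu=\psi^2\,d\rho\quad(\lambda<0),\qquad d\mu=\frac1\pi\big[|\psi|^2+\mathrm{Re}(R\psi^2)\big]dk\quad(k>0).\tag{9}$$
Since $G(-\kappa^2)=1/(2\kappa)+\mathcal O(\kappa^{-3})$, the finite signed measure $d\mu-dk/\pi$ has total mass zero. Hence
$$\int\psi^2d\rho+\frac1\pi\int_0^\infty\big[(1-|R|)|\psi|^2-1\big]dk\le0.\tag{10}$$

In the upper half-plane, $F$ has finitely many zeros $k=is_j$. They are simple, and the $-s_j^2$ are the Dirichlet eigenvalues of $H$ on $(x,\infty)$. On the real axis $F$ is smooth, with at most a simple zero at $k=0$. The Poisson–Jensen formula and its limit as $\kappa\to\infty$ read
$$\begin{aligned}\log F(i\kappa)^2&=\frac1\pi\int_0^\infty\frac{2\kappa\log|\psi|^2}{\kappa^2+k^2}\,dk-2\sum_jg(\kappa,s_j),\\ \frac I2&=\frac1\pi\int_0^\infty\log|\psi|^2\,dk-2\sum_js_j,\end{aligned}\tag{11}$$
where $g(\kappa,s)=\log|(\kappa+s)/(\kappa-s)|\ge0$.

For $f=1+\int_0^\infty\chi(y)e^{iky}dy$, with $\chi\in L^1\cap L^2$ real, consider
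$$\mathcal J[f]=\frac1{2\pi}\int_{\mathbb R}\big(|f-1|^2+R\Lambda f^2\big)dk+\int\Lambda f^2\,d\rho .$$
This functional is convex, because $|R|\le1$ and $\rho\ge0$. Its Euler–Lagrange equation is the Gel'fand–Levitan–Marchenko equation, which is solved by $f=F$. Evaluating that equation at $y=0$ shows that the minimum is $-\chi(0)=-I/2$. Thus every such $f$ satisfies
$$-\tfrac12I(x)\le\mathcal J[f].\tag{12}$$

**Bounds in terms of the width.** Let $Y$ be a bounded potential of compact support, with transmission coefficient $1/a$ and eigenvalues $-\eta_j^2$. The trace formulas [16] are
$$\frac2\pi\int_0^\infty\log|a|^2dk=\int Y\,dx+4\sum\eta_j,\qquad\frac8\pi\int_0^\infty k^2\log|a|^2dk+\frac{16}3\sum\eta_j^3=\int Y^2dx.\tag{13}$$
For $Y=-|v|$ they give $\sum\eta_j\le N_b+\sum\eta_j^3\le L$.

Put $v_\pm=v\mathbf 1_{\pm x>0}$, and let $1/a_\pm$ be their transmission coefficients. The operators $-\partial_x^2+v_\pm$ and $H+1$ at $t=0$ all dominate $-\partial_x^2-|v|$. So each has at most $N_b$ negative eigenvalues, with $\sum\eta_j\le L$. By (13),
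$$\int_0^\infty(1+k^2)\log|a_\pm|\,dk\le CL.$$
For real $k$, write $|a_\pm|=\cosh d_\pm$ with $d_\pm\ge0$. Gronwall's inequality gives $d_\pm(k)\le L/k$ for $k>0$. Also $d_\pm\le C(\log|a_\pm|+\log^{1/2}|a_\pm|)$, so the Cauchy–Schwarz inequality gives $\int_0^\infty d_\pm\,dk\le CL$.

Write $|R|=\tanh d$. In flux-normalized plane waves, the transfer matrix across the line has norm $e^d$. It is the product of the matrices for $v_+$, the bare step and $v_-$. Therefore
$$d\le d_+(k)+\tfrac12\log(k_1/k)+d_-(k_1).$$
We have $1-|R|\ge e^{-2d}$ and $d_-(k_1)\le L$, and $dk\le\sqrt2\,dk_1$ for $k\ge1$. It follows that
$$\int_0^\infty\log\frac1{1-|R|}\,dk\le CL,\tag{14}$$
$$1-|R|\ge\frac{e^{-2L}\,k}{4k_1|a_+|^2}\qquad(k>0).\tag{15}$$

Now let $0<\kappa<1$ and $x=t=0$. Then $|\varphi|,|\varphi_x|\le e^{d_-(k_1)}$, and Gronwall's inequality gives $|\psi|+|\psi_x|\le(2+L)e^{L/\kappa}$. So $\log_+(1/\rho')\le2d_-(k_1)+CL/\kappa+\log(1/k_1)$. Since $\kappa\,d\kappa/k_1=|dk_1|$,
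$$\int_0^1\log_+\!\Big(\frac1{\rho'}\Big)\frac{\kappa^3\,d\kappa}{k_1}\le CL.\tag{16}$$

Let $\phi$ be a unit vector in the spectral subspace of $H$ for $(-1,0)$, still at $t=0$. Then $\|\phi''\|_2\le2+L^{1/2}\|\phi\|_\infty$ and $\|\phi\|_\infty\le\|\phi''\|_2^{1/4}$. Hence $|\phi(0)|+|\phi'(0)|\le CL$. By the eigenfunction expansion, the squared norms of these two evaluation functionals are $\int_{(0,1)}\psi^2d\rho$ and $\int_{(0,1)}\psi_x^2d\rho$. As $2\kappa a_+=\kappa\psi-\psi_x$ at $x=t=0$, we get
$$\int_{(0,1)}\kappa^2a_+^2\,d\rho\le CL^2.\tag{17}$$

By a *Blaschke product* we mean a finite product of factors $(\kappa-s)/(\kappa+s)$ with $s>0$. Let $B_0$ have one factor for each zero of $a_+$ and one for each atom of $\rho$. Its degree is at most $2N_b$, and the sum of its zeros is at most $CL$. Since $|a_+|\ge1$ for real $k$, the maximum principle gives $|B_0|\le|a_+|$ in the upper half-plane.

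## 3. Long-time asymptotics

We express $\mathcal E$ through two quantities: the mass $I(x)$, and the number of waves to the right of $x$. Only one-sided bounds on them are needed.

### 3.1. Shock front

Take $x=4t$ and $f=B_0\,\kappa/(\kappa+L)$ in (12). For real $k$ we have $|f|\le1$, so $|f-1|^2\le2\,\mathrm{Re}(1-f)$. By residues, the integral of the latter against $dk/2\pi$ is $L$ plus twice the sum of the zeros of $B_0$. By (14), $\int|R|\,dk\le CL$. Finally, $f$ vanishes at the atoms of $\rho$, while $\Lambda\le1$ and $f^2\le\kappa^2a_+^2/L^2$ on $(0,1)$. With (17), this gives
$$-I(4t)\le CL.\tag{18}$$

The conservation law
$$\partial_t(q+1)^2=\partial_x\big[4q^3+6q^2-2(q+1)q_{xx}+q_x^2\big]$$
shows that $\int[(q+1)^2-\mathbf 1_{x>0}]\,dx$ has time derivative $-2$. Initially this integral is at most $2L$. Hence
$$D:=\int_{-\infty}^{4t}(q+1)^2dx+\int_{4t}^\infty q^2dx\le2L+2t-2I(4t).\tag{19}$$

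Set
$$\delta=\sqrt{L/t},$$
and let $\delta_0<1$ be a small absolute constant, fixed in §3.2. If $\delta>\delta_0$, take $\Delta=0$. Since $|Q+1|\le1$ in the fan, $\mathcal E\le2D+20t\le CL$, which proves (6). We assume from now on that $\delta\le\delta_0$.

### 3.2. DSW

**The Whitham mass and wave count.** The two measures below are the density of states of the cnoidal wave and the equilibrium measure behind the $g$-function of [6]; compare [17].

Fix $m\in(0,1)$. Let $r(\kappa)=\sqrt{(\kappa^2-m)(\kappa^2-1)}\sim\kappa^2$, with cuts $\pm[\sqrt m,1]$. Thus $r<0$ on $(0,\sqrt m)$ and on the imaginary axis. Define $\alpha$ and $\beta$ by
$$\int_0^{\sqrt m}\frac{s^2-\alpha}{|r(s)|}\,ds=0,\qquad\int_0^{\sqrt m}\frac{(s^2-\beta)(s^2-m)}{|r(s)|}\,ds=0.$$
Then $\alpha=1-E/K$. The ratio $\beta/m$ is the mean of $y^2$ on $(0,1)$ for the weight $\sqrt{(1-y^2)/(1-my^2)}$. Raising $m$ multiplies this weight by an increasing function of $y$, so $\beta/m$ increases from $1/4$ to $1/3$.

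Put $\xi=12\beta-6(1-m)$. It increases from $-6$ to $4$, with $\xi'\ge6$. Moreover,
$$12(s^2-\beta)(s^2-m)=4\big[3s^4-2(1+m)s^2+m\big]+(V-\xi)(s^2-\alpha).\tag{20}$$
To see this, note that the coefficients of $s^4$ and $s^2$ agree. The bracket is $r\,(sr)'$, so both sides integrate to zero against $ds/|r|$ on $(0,\sqrt m)$, and the constant terms agree too. Setting $s^2=m$ in (20) shows that this $\xi$ is the function (4).

Let $x=\xi(m)t$. On $[\sqrt m,1]$ define the positive measures
$$d\omega=\frac{s^2-\alpha}{\pi|r|}\,ds,\qquad d\nu=\frac{12t\,(s^2-\beta)(s^2-m)}{\pi|r|}\,ds.$$
By Cauchy's formula,
$$\int\frac{2s\,d\omega}{\kappa^2-s^2}=\frac{\kappa^2-\alpha}{r}-1,\qquad\int\frac{2s\,d\nu}{\kappa^2-s^2}=\frac{12t(\kappa^2-\beta)(\kappa^2-m)}{r}-12t\kappa^2+x.\tag{21}$$
Since $\partial_\kappa g=-2s/(\kappa^2-s^2)$, integrating the real parts from $\kappa=0$ gives
$$\int g(\kappa,s)\,d\omega(s)\le\kappa\quad(\kappa>0),\tag{22}$$
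and, for $0<\kappa\le1$,
$$h(\kappa):=\kappa x-4\kappa^3t+\int g(\kappa,s)\,d\nu(s)=12t\int_0^{\min(\kappa,\sqrt m)}(\beta-s^2)\sqrt{\frac{m-s^2}{1-s^2}}\,ds\ge0.\tag{23}$$
In both cases the sign holds because, on $(0,\sqrt m)$, the integrand changes sign once and has integral zero. From $\beta\ge m/4$ we also get
$$h(\kappa)\ge2t\,m^{3/2}\kappa\qquad(0<\kappa\le\sqrt m/4).\tag{24}$$

Legendre's relation gives $\int d\omega=1/(2K)$. Expanding (21) at infinity gives $4\int s\,d\omega=-\bar q$ and $16\int s^3d\omega=(1-m)^2-V\bar q$, where $\bar q=1-m-2E/K$. Together with (20), these evaluate the Whitham wave count and mass:
$$N_W:=\int d\nu=\frac{Vt-x}{2K},\qquad I_W:=4\int(sx-4s^3t)\,d\omega=(Vt-x)\bar q-(1-m)^2t.$$
In particular,
$$2I_W+8EN_W-2(1-m)(4t-x)=-6(1-m)^2t.\tag{25}$$
Also, (4) says that $V-\xi=2K/(dK/dm)$. So $N_W$ is stationary in $m$, and $dN_W/dx=-1/(2K)$ across the fan.

**The mass.** We use Szegő's entropy argument, in the manner of the sum rules in [18]. By (21),
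$$p(k):=1-\int\frac{2s\,d\omega}{s^2+k^2}=\frac{k^2+\alpha}{\sqrt{(k^2+m)(k^2+1)}}\in(0,1),\qquad\frac1\pi\int_0^\infty(1-p)\,dk=\int d\omega.$$
Integrate the first line of (11) against $\omega$ and subtract it from the second. By (22), the zeros contribute a nonpositive term. Since $\psi^2=\Lambda F^2$, we are left with
$$\tfrac12(I-I_W)\le\int\log\psi^2\,d\omega+\frac1\pi\int_0^\infty p\log|\psi|^2\,dk.$$
The inequality $\log y\le y-1$ gives
$$\omega'\log\psi^2\le\psi^2\rho'-\omega'+\omega'\log\frac{\omega'}{\rho'},\qquad p\log|\psi|^2\le(1-|R|)|\psi|^2-p+\log\frac1{1-|R|}.$$
Integrating these and using (10), we obtain
$$\tfrac12(I-I_W)\le\int\log\frac{\omega'}{\rho'}\,d\omega+\frac1\pi\int_0^\infty\log\frac1{1-|R|}\,dk.$$
The right side does not depend on $t$.

Now $\omega'\le s^2[(s^2-m)(1-s^2)]^{-1/2}$. Hence $\iint(\omega')^{3/2}\,ds\,dm\le C$ and $\int_0^{s^2}\omega'\,dm\le2s^3/\sqrt{1-s^2}$. By (14) and (16),
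$$\int_0^1(I-I_W)_+\,dm\le CL.\tag{26}$$
Here and below, integrands in $dm$ are evaluated at $x=\xi(m)t$.

**The wave count.** Let $N(x)$ be the number of zeros in $(x,\infty)$ of the real solution $\psi$ with $\kappa=\delta$. By Sturm's theorem, $N(x)$ is the number of $s_j>\delta$. We will prove that
$$N-N_W\le CL\log^2(2/m).\tag{27}$$
The method is modeled on the use of rational approximation to bound singular values of Hankel operators; see [19] for its role in KdV theory.

**Lemma 1.** *There is an absolute constant $C_1$ such that $N(x)\le\deg B+3N_b+1$ for every Blaschke product $B$ satisfying*
$$\kappa^{-5}\Lambda B^2\le e^{-C_1L}\qquad(\delta\le\kappa\le1).\tag{28}$$

*Proof.* By the min–max principle, at most $N_b+1$ of the $s_j$ lie in $[1,\infty)$. Let $s_1,\dots,s_n$ be those in $(\delta,1)$, and suppose that $n>\deg B+2N_b$. For real $c_j$, put
$$\sigma(\lambda)=\sum_{j=1}^n\frac{c_j}{\lambda+s_j^2},\qquad f=(\delta+\kappa)\,\sigma(-\kappa^2)\,F.$$
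The function $f$ lies in the Hardy space $H^2$ of the upper half $k$-plane, and it is real for real $\kappa$. Counting dimensions, we can choose $\sigma\ne0$ so that $f$ is divisible by $B_0B$.

At $\lambda=-s_j^2$, the Green's function vanishes together with $\psi$, and the density of $\mu$ has a double zero. So $\int(\lambda+s_j^2)^{-1}d\mu=0$. Partial fractions then give
$$\int(\lambda+\delta^2)\sigma^2\,d\mu=\sum_jc_j^2(\delta^2-s_j^2)\int\frac{d\mu}{(\lambda+s_j^2)^2}<0.$$
On the left, the range $0<\kappa\le\delta$ contributes a nonnegative amount, and the atoms contribute nothing. By (9), therefore,
$$A:=\frac1\pi\int_0^\infty(1-|R|)|f|^2dk<\int_{(\delta,1)}\Lambda f^2\,d\rho.\tag{29}$$

The function $f_1=\dfrac{\kappa}{\kappa+1}\dfrac f{a_+B}$ also lies in $H^2$, because $|B_0|\le|a_+|$. By (15), $\|f_1\|_{L^2(\mathbb R)}^2\le Ce^{2L}A$. Cauchy's formula gives $f_1(i\kappa)^2\le\|f_1\|_{L^2(\mathbb R)}^2/(4\pi\kappa)$. So $f^2\le Ce^{2L}A\,\kappa^{-3}a_+^2B^2$ on $(0,1)$. By (17) and (28), the right side of (29) is at most $CL^2e^{(2-C_1)L}A$. For large $C_1$ this is a contradiction. ∎

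To construct $B$, we replace $\nu$ by point masses, as is usual in weighted approximation [20]. The loss must be bounded uniformly in $t$ and $m$.

**Lemma 2.** *There is a Blaschke product $B_1$ of degree at most $N_W+2$ such that $\Lambda B_1^2\le Ce^{-2h}$ on $(0,1]$.*

*Proof.* Write $\nu'=\tau(s)/\sqrt{1-s}$. Logarithmic differentiation gives $0\le(s-\sqrt m)\tau'/\tau\le3$. So $\tau$ and $\nu'$ increase, and doubling $s-\sqrt m$ multiplies $\tau$ by at most $8$.

Put $n=N_W$, and define $s(y)$ by $\nu([\sqrt m,s(y)])=y$ for $0\le y\le n$. Take the zeros of $B_1$ at $s(0),s(1),\dots,s(\lfloor n\rfloor)$ and $s(n)$. They divide $[\sqrt m,1]$ into cells of mass at most one. By (23), it suffices to show that, for fixed $\kappa$, the errors
$$\int_Jg(\kappa,s)\,d\nu-\tfrac12\big[g(\kappa,s_-)+g(\kappa,s_+)\big]$$
of the cells $J=[s_-,s_+]$ add up to at most $C$.

*Each single error is at most $C$.* On the right half of $J$ we have $\tau\ge\tau(s_+)/8$. This yields $\nu'(s)\le16\,[\,|J|(s_+-s)]^{-1/2}$ on $J$. The triangle inequality gives
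$$g(\kappa,s)\le g(\kappa,s_\pm)+\log\big(1+2|J|/|\kappa-s|\big)\qquad(s\in J).$$
By the bound on $\nu'$, the last term has $\nu$-integral at most $C$. We use this for the first cell, the last two cells, and the cells containing $\kappa$.

*The remaining errors are summable.* Let $\zeta=s''(y)/s'(y)=-\nu''/(\nu')^2$. Then
$$|\zeta|\le\frac1{\nu'}\Big(\frac3{s-\sqrt m}+\frac1{2(1-s)}\Big).$$
We always have $(s-\sqrt m)\nu'\ge y$. When $1-s\le s-\sqrt m$, we also have $16(1-s)\nu'\ge n-y$. So $|\zeta|\le4/y+8/(n-y)$.

Put $\Gamma(y)=g(\kappa,s(y))$ and $z_\pm=s'/(\kappa\pm s)$. Then $0<z_+\le1/y$, and
$$\Gamma''=(z_-^2+\zeta z_-)+(\zeta z_+-z_+^2)\ge-\frac{\zeta^2}4-\frac{|\zeta|}y-\frac1{y^2}\ge-\frac C{\min(y,n-y)^2}.$$
The error on $j\le y\le j+1$ equals $-\frac12\int(y-j)(j+1-y)\Gamma''dy$. It is therefore at most $C/\min(j,n-j-1)^2$, and these bounds have a bounded sum. ∎

We now prove (27). Let $\kappa_*=m^3/4$, which is at most $\sqrt m/4$. If $\delta\le\kappa\le\kappa_*$, then $m^3\ge\delta$, and (24) gives $h\ge2t\delta^{3/2}=2L\delta^{-1/2}$. Hence
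$$\kappa^{-5}\Lambda B_1^2\le C\delta^{-5}e^{-4L/\sqrt\delta}\le e^{-C_1L}$$
on this range, once $\delta_0$ is small enough. This fixes $\delta_0$.

For the range $[\kappa_*,1]$, let
$$B_2=\prod_{j=0}^{\lceil\log_2(1/\kappa_*)\rceil}\Big(\frac{\kappa-2^{-j}}{\kappa+2^{-j}}\Big)^{l}.$$
Then $|B_2|\le3^{-l}$ there, and $|B_2|\le1$ for all $\kappa>0$. Since $h\ge0$, the product $B=B_1B_2$ satisfies (28) for some integer $l\le C[L+\log(2/m)]$. Lemma 1 now gives (27).

**The phase.** Let $w=\psi_x/\psi$ at $\kappa=\delta$, so that
$$w_x=q+\delta^2-w^2.$$
This is Miura's transformation [21], with poles allowed. Between consecutive zeros of $\psi$, the function $w$ passes from $+\infty$ to $-\infty$. Define
$$S(w,m)=\sqrt{(w^2+1+m)^2-4m},\qquad P(w,m)=w^2+1+m-S.$$
Note that $S\ge\max(w^2,1-m)$ and $P(w,0)=0$. Also $S^2=(w^2-1+m)^2+4w^2$, so $|S_m|\le1$.

Substitute $w=\mathrm{cn}\,y\,\mathrm{dn}\,y/\mathrm{sn}\,y$, with $0<y<2K$. Then $w^2+1+m=\mathrm{sn}^{-2}y+m\,\mathrm{sn}^2y$, and so
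$$S=\mathrm{sn}^{-2}y-m\,\mathrm{sn}^2y=-\frac{dw}{dy},\qquad P=2m\,\mathrm{sn}^2y.$$
At fixed $w$ we have $P_m=1-S_m=(2-P)/S$. Consequently
$$0\le P_m\le2\min(1,w^{-2}),\qquad\int_{\mathbb R}P_m\,dw=2\int_0^{2K}\mathrm{dn}^2y\,dy=4E.\tag{30}$$

In the fan, with $m=m(x/t)$, we define
$$\Theta(w,m)=\frac1{2K}\int_w^\infty\frac{dw'}{S(w',m)},\qquad\Delta=\Theta(w,m)-N+N_W.\tag{31}$$
Here $0\le\Theta\le1$. At a zero of $\psi$, both $\Theta$ and $N$ drop by one, so $\Delta$ is continuous. Since $x-Vt+2K\Delta=y-2KN$, the wave (8) with this shift is
$$Q=P(w,m)-1-m.$$

Finally, $P^2-2(w^2+1+m)P+4m=0$. Expanding the square therefore gives the exact identity
$$(q-Q)^2=(q+1+m)^2-4m-2Pw_x+2\delta^2P.\tag{32}$$
As in Bogomolny's argument [22], a square has been written as conserved densities plus a winding term.

### 3.3. Trailing edge and the whole line

The region behind the DSW is already contained in $D$, so it needs no separate analysis. We have
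$$\mathcal E=D+\int_{\rm fan}\big[(q-Q)^2-(q+1)^2\big]dx.$$
The last term in (32) contributes at most $40t\delta^2=40L$.

Regard the rest of the integrand as a function of $m$, with $q$, $w$ and $w_x$ fixed. It vanishes at $m=0$. Its derivative is $2q-2(1-m)-2P_mw_x$, which is bounded by (30). So Fubini's theorem gives
$$\mathcal E\le D+40L+\int_0^1dm\int_{\xi(m)t}^{4t}\big[2q-2(1-m)-2P_m(w,m)w_x\big]dx.$$
In the inner integral $m$ is constant. The zeros of $\psi$ cut its range into at most $N+1$ intervals. By (30), the last term contributes at most $8E$ on each. The inner integral is thus at most
$$2I-2I(4t)-2(1-m)(4t-x)+8E(N+1),\qquad x=\xi(m)t.$$

Now insert (19) and (25). The terms that grow with $t$ cancel, because $2t-6t\int_0^1(1-m)^2dm=0$. What remains is
$$\mathcal E\le42L-4I(4t)+\int_0^1\big[2(I-I_W)+8E(N-N_W+1)\big]dm.\tag{33}$$
Since $1\le E\le\pi/2$, the estimates (18), (26) and (27) give $\mathcal E\le CL$.

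Next, $\mathcal E\ge0$. So the same estimates and (33) also bound $\int_0^1(N_W-N)_+\,dm$ by $CL$. By (31), $\int_0^1|\Delta|\,dm\le CL$.

For the wavenumber, note that $w_x=q+\delta^2-Q-S$. Differentiating (31) gives
$$\Delta_x=-\frac{q+\delta^2-Q}{2KS}+\Theta_m\,m_x.$$
The function $\Theta$ is a ratio of two integrals of $1/S$, and $|S_m/S|\le1/(1-m)$. So $|\Theta_m|\le2/(1-m)$. Also $0<m_x\le1/(6t)$. Hence
$$(1-m)|\Delta_x|\le|q-Q|+\delta^2+1/t.$$
Since $t\ge L\ge1$, the square of the right side has integral at most $CL$ over the fan. This proves (6) for smooth data with $v$ of compact support.

**General data.** Laurens [13] proved that (7) is globally well posed for $H^{-1}$ perturbations of a smooth step. The solution depends continuously on the data in $H^{-1}$, and it is the classical solution when the data are smooth.

Let $L<\infty$. Truncating $v$ to a bounded interval does not increase $N_b$. For potentials supported in a fixed interval, Sturm's theorem identifies $N_b$ with the number of negative Neumann eigenvalues on that interval. These eigenvalues are simple and depend continuously on the potential in $L^2$. A sufficiently fine smoothing of the truncated data therefore raises $N_b$ by at most one. We obtain smooth data of the kind already treated, with $v_n\to v$ in $L^1\cap L^2$ and $L_n\le3L$.

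At fixed $t$, the corresponding shifts $\Delta_n$ are bounded in $H^1$ on compact subsets of the fan. A subsequence converges locally uniformly, and locally weakly in $H^1$, to some $\Delta$. Then $Q_n-Q\to0$ in $L^2$, while $q_n-q\to0$ in $H^{-1}$. Each term in (6) is lower semicontinuous under these limits. The theorem is proved. ∎

## 4. Discussion

### 4.1. Comparison with lower bounds

We work in the variables of (7), with $\ell$ large. In both examples the data are smooth, take values in $[-4,0]$, and equal the step outside $(-1,\ell+1)$. In both, $L$ is comparable to $\ell$.

*The distance bound is optimal at every time.* Let $q(x,0)=-4$ on $(0,\ell)$. Comparison with the Dirichlet problem on $(0,\ell)$ shows that $H+2$ has at least $\lfloor\ell/\pi\rfloor$ eigenvalues in $(-\infty,-1]$. These do not change with $t$. Every wave (8) satisfies $Q\ge-2$. So the min–max principle and (13), with $Y=\min(q+2,0)$, give
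$$\mathcal E\ge\int Y^2dx\ge\tfrac{16}3\lfloor\ell/\pi\rfloor$$
for all $t$ and all $\Delta$.

*The merging time is optimal for two steps.* Let $q(\cdot,0)$ be monotone and equal to $-1/2$ on $(0,\ell)$. Let $\chi$ be a fixed smooth function of unit integral, supported in either $(1/4,3/8)$ or $(5/8,3/4)$. By (7),
$$\frac d{dt}\int q\,\chi(x/\ell)\,dx=\int\Big(-\frac{3q^2\chi'}\ell+\frac{q\chi'''}{\ell^3}\Big)dx.$$
For $t\le\ell/16$, the theorem gives $\int_{\ell/4}^\infty q^2dx\le C\ell$, so the right side is $\mathcal O(1)$. Both averages $\ell^{-1}\int q\,\chi(x/\ell)\,dx$ therefore stay in $[-3/4,-1/4]$ for $t\le c_0\ell$, where $c_0<1/40$ is an absolute constant.

During that time the fan is shorter than $\ell/4$. So any translate of $Q$ is identically $0$ or $-1$ on one of the two supports. Its squared distance from $q$ is then at least $\ell/C$. Thus $\mathcal E/t$ cannot be small before a time of order $\ell$.

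### 4.2. Comparison with Burgers' equation

Ablowitz and Baldwin [1] likened merging DSWs to merging viscous shocks. Burgers shocks are stable in $L^2$, up to a shift, under perturbations of any size [23]. Chen, Eun, Kang and Shen [24] extended this to KdV–Burgers shocks, in ranges where the viscosity is positive.

Estimate (6) is a counterpart with no dissipation. The shift now depends on position. The distance is bounded but need not decay, as §4.1 shows.

### 4.3. Comparison with Riemann–Hilbert asymptotics

For fixed, exponentially decaying data, and away from the edges, the result of [7] is more precise than (6). We do not compute the limit of $\Delta$, obtain a pointwise rate, or describe the radiation and solitons individually.

On the other hand, the error constant in [7] depends on the data and on the sector, so it gives no merging time. Estimate (6) covers the whole line and all times. It needs no derivatives of the data, and a finite first moment is enough decay. Its dependence on the data is explicit and of optimal order.

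### 4.4. Conclusion

For step-like data of width $L$, everything other than one single-phase DSW carries a squared $L^2$ norm of at most $\mathcal O(c^4L)$. This includes multiphase regions, solitons and radiation, at all times and for every $\varepsilon$. The DSW therefore dominates the solution once $c^2t\gg L$, and in general no sooner.
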